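\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\F{\mathbb{F}}
\def\Lag{\mathcal{L}}
\def\d{\partial}
\def\id{\operatorname{id}}
\def\Gr{\operatorname{Gr}}
\def\ip#1{\langle #1\rangle}

\begin{document}

\title{Infinitely many knots with the same conormal bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $n\geq 28$, we construct infinitely many knotted $n$-spheres in
$\R^{n+2}$ whose complements have distinct homotopy types but whose unit
conormal bundles are all Legendrian isotopic. Their full conormal bundles are
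Hamiltonian isotopic as well. The examples come from a local move which changes
an unstable linking class. We also show that, in high codimension, the conormal
of a sphere can be unlinked from that of a linear subspace exactly when all
stable James--Hopf invariants of the linking class vanish.
\end{abstract}

\maketitle

%*********************************************************************
\section{Introduction}

A submanifold $K$ of a smooth manifold $M$ determines a Lagrangian submanifold
of $T^*M$, its conormal bundle, and a Legendrian submanifold of the cosphere
bundle $ST^*M$, its unit conormal bundle. A program going back to Arnold and
Eliashberg proposes to study $K$ through the symplectic topology of these
objects; see \cite{EE} for a survey. For knots in $\R^3$ it has succeeded
completely. Ng introduced knot contact homology in \cite{Ng1} and showed in
\cite{Ng2} that it detects the unknot, and his invariant was identified with
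the Legendrian contact homology of the conormal torus in \cite{EENS}. Shende
\cite{She} then proved that the Legendrian isotopy class of the conormal torus
determines a knot up to mirror image, and Ekholm, Ng and Shende \cite{ENS}
recovered this from an enhancement of knot contact homology. Both proofs work
by reconstructing the knot complement.

It is natural to ask whether the same is true in all dimensions (see
\cite[Section~1]{Oka}), and the results so far have been positive. The unit
conormal of a compact submanifold of $\R^d$ determines the integral group ring
of the fundamental group of the complement \cite{She}. Asplund \cite{Asp}
recovered the chains on the based loop space of the complement from Floer
theory, and so distinguished certain high-dimensional knots with group $\Z$
from the unknot. Okamoto \cite{Oka} used the unit conormal to distinguish
embeddings of codimension at least four.

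In this paper we show that the conormal of a high-dimensional knot does not
determine the homotopy type of its complement, even up to finite ambiguity. For
every $n\geq 28$ we produce infinitely many knots $S^n\subset\R^{n+2}$, no two
with homotopy equivalent complements, whose unit conormals are Legendrian
isotopic. The isotopies extend to Hamiltonian isotopies of the full conormal
bundles. Thus no refinement of knot contact homology which depends only on the
conormal, whether defined by holomorphic curves, sheaves or generating
functions, can be a complete invariant of knots in these dimensions.

The same examples bear on a question which originates with Smith: can a
compactly supported Hamiltonian isotopy of a conormal bundle change the knot
type of its clean intersection with the zero section? See
\cite[Question~1.1]{AO} for this question in $\R^3$, and for the constraints
found there. For knots of dimension $n\geq 28$ the answer is yes.

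Our examples differ by a local move, in which a thin tube in $K$ is rerouted so
as to link another thin tube according to a class $\alpha\in\pi_p(S^m)$. The
main technical result is that the move does not affect the conormal when there
is enough room and the adjoint of $\alpha$ in $\pi_{p-1}(\Omega S^m)$ is stably
trivial. A generator of $\pi_9(S^3)\cong\Z/3$ has this property. The hypothesis
on $\alpha$ cannot be weakened, since for a sphere linking a linear subspace we
prove that it is also necessary. By contrast, the bound $n\geq28$ comes from
general position and is presumably not optimal; we prove nothing for
$2\leq n\leq 27$.

Section~\ref{sec:defs} defines the move and states the results, and
Section~\ref{sec:motivation} explains informally why the move should be
invisible to the conormal. The differential topology behind the proof is in
Section~\ref{sec:hyper}, and the Hamiltonian isotopy is built in
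Section~\ref{sec:invariance}. We construct the knots and tell their complements
apart in Section~\ref{sec:computations}. Section~\ref{sec:converse} proves the
necessity of the hypothesis on $\alpha$.

%*********************************************************************
\section{Definitions and main results}
\label{sec:defs}

\subsection{Conormal equivalence}

All manifolds are smooth, and an \textit{$n$-knot} is a submanifold of
$\R^{n+2}$ diffeomorphic to $S^n$. As in \cite{Ng1}, we write
$\Lag K\subset T^*M$ for the conormal bundle of a properly embedded submanifold
$K\subset M$, and $LK\subset ST^*M$ for its unit conormal bundle.

\begin{definition}
A \textit{conical isotopy} of $T^*M$ is a Hamiltonian isotopy $\Phi_s$,
$0\leq s\leq1$, whose Hamiltonians vanish over the complement of a compact
subset of $M$ and are fiberwise homogeneous of degree $1$ outside a compact
subset of $T^*M$. Submanifolds $K,K'\subset M$ are \textit{conormally
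equivalent} if $\Phi_1(\Lag K)=\Lag K'$ for some conical isotopy.
\end{definition}

Conical isotopies form a group, which contains the cotangent lifts of compactly
supported isotopies of $M$. We regard $ST^*M$ as the boundary of the fiberwise
compactification of $T^*M$; a conical isotopy then induces a compactly
supported contact isotopy of $ST^*M$. When we say that something holds
\textit{near} a subset of $T^*M$, we mean that it holds on a neighborhood of
the closure of that subset in the compactification.

\begin{theorem}
\label{thm:main}
For each $n\geq 28$, there are infinitely many conormally equivalent $n$-knots,
no two of which have homotopy equivalent complements. There is also a pair of
such knots whose groups are both $\Z$.
\end{theorem}

\noindent The proof is given in Section~\ref{sec:computations}.

\begin{corollary}
Let $K,K'$ be conormally equivalent knots as in Theorem~\ref{thm:main}. Then
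$LK$ and $LK'$ are Legendrian isotopic. Moreover, there is a compactly
supported Hamiltonian diffeomorphism $\varphi$ of $T^*\R^{n+2}$ such that
$\varphi(\Lag K)$ meets the zero section cleanly along $K'$.
\end{corollary}

\begin{proof}
The first statement follows by passing to the boundary at infinity. For the
second, let $D$ be the unit disk bundle, and cut off the Hamiltonian of
$\Phi_s$ outside a disk bundle containing $\Phi_s(\Phi_1^{-1}(D))$ for all $s$.
The resulting time-one map satisfies $\varphi(\Lag K)\cap D=\Lag K'\cap D$.
\end{proof}

\subsection{The move}
\label{ssec:move}

Fix $p,m\geq2$, and write $\hat\alpha\in\pi_{p-1}(\Omega S^m)$ for the adjoint
of $\alpha\in\pi_p(S^m)$.

\begin{definition}
For $k\geq1$, the class $\alpha$ is \textit{$k$-negligible} if the suspension
$\Sigma^k\hat\alpha\in\pi_{p-1+k}(\Sigma^k\Omega S^m)$ is zero. It is
\textit{negligible} if it is $k$-negligible for some $k$.
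\end{definition}

By the Freudenthal theorem, a negligible class is $p$-negligible. In view of
the James splitting $\Sigma\Omega S^m\simeq\bigvee_{j\geq1}S^{j(m-1)+1}$
\cite{Jam}, a class is negligible exactly when all of its James--Hopf
invariants, the first of which is the class itself, are stably trivial. We take
homotopy groups of spheres from \cite{Tod}.

\begin{lemma}
\label{lem:example}
Every element of $\pi_9(S^3)\cong\Z/3$ is $3$-negligible.
\end{lemma}

\begin{proof}
We have $\Sigma^3\Omega S^3\simeq S^5\vee S^7\vee S^9\vee S^{11}\vee\cdots$. By
Hilton's theorem \cite{Hil}, $\pi_{11}$ of this space is
\[
\pi_{11}(S^5)\oplus\pi_{11}(S^7)\oplus\pi_{11}(S^9)\oplus\Z^2
\cong\Z/2\oplus0\oplus\Z/2\oplus\Z^2,
\]
which has no $3$-torsion.
\end{proof}

To define the move, let $d=p+(m+1)+q$, and use coordinates $(b,x,y)$ on
$\R^d=\R^p\times\R^{m+1}\times\R^q$. Fix a point $e$ of the unit sphere
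$S^m\subset\R^{m+1}$, and set
\[
P=\R^p\times\{0\}\times\R^q,\qquad \Gamma=\R^p\times\{e\}\times\{0\}.
\]
Represent $\alpha$ by a smooth map $f\colon\R^p\to S^m$ which equals $e$
outside the unit ball and along some closed ray from the origin. For any map
$g\colon\R^p\to\R^{m+1}$, let $\sigma_g$ be the shear
\[
\sigma_g(b,x,y)=(b,\,x+g(b)-e,\,y).
\]
Thus $\sigma_f(\Gamma)$ winds around $P$ according to $\alpha$.

\begin{definition}
\label{def:move}
Let $K\subset M$ be a submanifold which meets some chart $\R^d\subset M$ in the
union of two tubes
\[
T_P=\R^p\times N_1\times\R^q,\qquad T_\Gamma=\R^p\times\bigl((e,0)+N_2\bigr),
\]
where $N_1\subset\R^{m+1}$ and $N_2\subset\R^{m+1}\times\R^q$ are closed
submanifolds lying within distance $1/3$ of the origin. An
\textit{$\alpha$-move} on $K$ replaces $T_\Gamma$ by $\sigma_f(T_\Gamma)$ and
leaves the rest of $K$ unchanged.
\end{definition}

\noindent The result of the move is an embedded submanifold diffeomorphic to
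$K$.

\begin{theorem}
\label{thm:move}
If $\alpha$ is $k$-negligible and $q\geq p+2k+2$, then submanifolds related by
an $\alpha$-move are conormally equivalent.
\end{theorem}

We prove Theorem~\ref{thm:move} in Sections~\ref{sec:hyper}
and~\ref{sec:invariance}. For the classes in Lemma~\ref{lem:example}, it
applies when $q\geq17$, that is, when $d\geq30$. Our last result, proved in
Section~\ref{sec:converse}, shows that negligible classes are exactly the
linking classes that the conormal fails to detect.

\begin{theorem}
\label{thm:sharp}
Suppose that $d\geq4p+m+3$. Let $K$ be an embedded $p$-sphere in
$\R^d\setminus P\simeq S^m$ which represents $\alpha\in\pi_p(S^m)$, and let
$K_0$ be a round $p$-sphere in a round ball disjoint from $P$. The following
are equivalent:
\begin{enumerate}
\item $\alpha$ is negligible;
\item some conical isotopy which is the identity near $\Lag P$ takes $\Lag K$
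to $\Lag K_0$;
\item $LK$ is Legendrian isotopic to $LK_0$ in the complement of $LP$.
\end{enumerate}
\end{theorem}

%*********************************************************************
\section{Motivation from generating functions}
\label{sec:motivation}

This section is informal, and nothing in it is used later.

A Legendrian link in a $1$-jet space $J^1(Z)$ can be formed from the zero
section and the $1$-jet of a function $F$. The two components are disjoint
exactly when $0$ is a regular value of $F$. Hence a smooth isotopy of the domain
$\{F\leq0\}\subset Z$ gives a Legendrian isotopy of the link. Eliashberg and
Gromov \cite{EG} used links of this kind to carry invariants from differential
topology into contact topology. We use them to construct isotopies.

There is a chart $J^1(Z)\subset ST^*\R^d$, with $Z=\R^p\times S^m\times\R^q$,
in which $LP$ is the zero section. In this chart the unit conormal of
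$\sigma_f(\Gamma)$ is the product of the $1$-jet of the function
$\ip{f(b),\xi}$ on $\R^p\times S^m$ with a cotangent fiber of $\R^q$. A
cotangent fiber can be tilted to the graph of $dQ$ for a nondegenerate
quadratic form $Q$ of \textit{any} index, by a symplectic map fixing the zero
section. After tilting, our link is described by the domain
\[
\{\ip{f(b),\xi}+Q(y)\leq0\}\subset Z.
\]
If $Q$ is positive definite, this domain is a tubular neighborhood of the graph
of $-f$, and it remembers $\alpha$. If $Q$ has index $k$, it is obtained from a
fixed domain by attaching one handle of index $p+k$, and the homotopy class of
that handle depends only on $\Sigma^k\hat\alpha$. The freedom to choose the
index of $Q$ has no counterpart for the submanifolds themselves, and it is the
source of our isotopies.

Domains obtained by attaching a single handle in this way are the tubes of
Waldhausen \cite{Wal}. The principle that they are governed, after
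stabilization, by the stable homotopy theory of a loop space is his. Families
of tubes, combined with a Legendre transform, also underlie the recent
counterexample to the nearby Lagrangian conjecture \cite{OAI}. We do not need
the results of either paper.

%*********************************************************************
\section{An isotopy of hypersurfaces}
\label{sec:hyper}

In this section and the next, we assume the hypotheses of
Theorem~\ref{thm:move}.

\subsection{Definitions}

Let $\nu=p+k$ and $l=q-k$, so that $l\geq\nu+2$. Write
$y=(y_-,y_+)\in\R^k\times\R^l$, and set
\[
Q(y)=\tfrac12\bigl(|y_+|^2-|y_-|^2\bigr),\qquad
Z=\R^p\times S^m\times\R^q,\qquad f_s=(1-s)e+sf.
\]
We need two auxiliary functions. The first is $\rho(y)=\rho_0(|y|^2/2)$, where
$\rho_0\colon[0,\infty)\to[0,1]$ has compact support, equals $1$ on $[0,7]$,
and satisfies $|\rho_0'|\leq1/6$. The second is a radial function
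$c\colon\R^p\to[0,3]$ such that $c>1$ for $|b|\leq1$ and $c=0$ for $|b|\geq2$,
and whose only critical point with $|b|<2$ is a nondegenerate maximum
$c(0)=3$. For $g=f_s$ and $s,\tau\in[0,1]$, define a function on $Z$ by
\[
F_{g,\tau}(b,\xi,y)=\ip{e,\xi}+\rho(y)\bigl(\ip{g(b)-e,\xi}+\tau c(b)\bigr)+Q(y).
\]
All of these functions agree outside a fixed compact set. Throughout this
section, isotopies of $Z$ are compactly supported.

\begin{proposition}
\label{prop:hyper}
Zero is a regular value of $F_{e,0}$ and of $F_{f,0}$, and there is an isotopy
$\psi_s$ of $Z$ such that $\psi_1(\{F_{f,0}\leq0\})=\{F_{e,0}\leq0\}$.
\end{proposition}

\subsection{Ancillary results}

The factor multiplying $\rho$ in $F_{g,\tau}$ has absolute value at most $5$.
It follows that $F_{g,\tau}$ has positive derivative with respect to $|y_+|^2$
and negative derivative with respect to $|y_-|^2$. In particular, all of its
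critical points lie in $\{y=0\}$, near which
\begin{equation}
\label{eq:near0}
F_{g,\tau}=\ip{g(b),\xi}+\tau c(b)+Q(y).
\end{equation}
Zero is a regular value of $F_{g,1}$ for every $g=f_s$. Indeed,
\eqref{eq:near0} is positive when $\tau=1$, $y=0$ and $|b|\leq1$, while the
critical values attained in $|b|>1$ are $\pm1$. Set
\[
A=\{F_{e,1}\leq0\},\qquad
A'=\{y_+=0\}\cap\bigl(\{|y_-|=4\}\cup\{|b|=2,\ \xi=-e\}\bigr).
\]
Each $F_{g,1}$ is negative on $A'$. For $g\in\{e,f\}$, define a map of pairs
\[
\kappa_g\colon\bigl(D^p\times D^k,\d(D^p\times D^k)\bigr)\to(Z,A'),\qquad
\kappa_g(b,v)=\bigl(2b,-g(2b),(4v,0)\bigr).
\]
The next lemma is the only place where the negligibility of $\alpha$ is used.

\begin{lemma}
\label{lem:homotopy}
The maps $\kappa_e$ and $\kappa_f$ are homotopic as maps of pairs.
\end{lemma}

\begin{proof}
Let $X=S^{p-1}\times\Omega S^m$, with loops based at $e$. Write points of the
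cone $CX$ as $(t,w,\gamma)$, with $t=0$ at the vertex and $t=1$ on $X$. The map
\[
\epsilon\colon CX\times D^k\to Z,\qquad
\epsilon(t,w,\gamma;v)=\bigl(2tw,-\gamma(t),(4v,0)\bigr)
\]
sends the join $X*S^{k-1}=(X\times D^k)\cup(CX\times S^{k-1})$ into $A'$.
Define $\hat g\colon S^{p-1}\to\Omega S^m$ by $\hat g(w)(t)=g(2tw)$; then
$\hat e$ is constant and $\hat f$ represents $\pm\hat\alpha$. If we identify
$D^p$ with $CS^{p-1}$, we have
\[
\kappa_g=\epsilon\circ\bigl(C(\id,\hat g)\times\id_{D^k}\bigr).
\]
Since $CX\times D^k$ is contractible, a map from a disk and its boundary to the
pair $(CX\times D^k,X*S^{k-1})$ is determined up to homotopy by its restriction
to the boundary. For $C(\id,\hat g)\times\id$, this restriction is the $k$-fold
suspension of $(\id,\hat g)\colon S^{p-1}\to X$. In $\pi_{p-1}(X)$, the classes
of $(\id,\hat f)$ and $(\id,\hat e)$ differ by the image of $\pm\hat\alpha$
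under the inclusion of the factor $\Omega S^m$. Their $k$-fold suspensions
therefore agree.
\end{proof}

\begin{lemma}
\label{lem:position}
Let $Z^+=\{F_{e,1}\geq0\}$. If two neatly embedded $\nu$-disks in $Z^+$ are
homotopic as maps $(D^\nu,S^{\nu-1})\to(Z,A)$, then an isotopy of $Z$ which
preserves $A$ carries one to the other.
\end{lemma}

\begin{proof}
The submanifold $Z_0=\{y_+=0\}$ has codimension $l\geq\nu+2$. It is transverse
to $\d A$, because the derivative of $F_{e,1}$ in $y_+$ vanishes along $Z_0$.
By general position we can move the two disks off $Z_0$ as maps into
$(Z^+,\d Z^+)$, and then move the homotopy between them off $Z_0$ as a homotopy
of maps into $(Z,A)$.

Along each ray on which only $|y_+|$ varies, $F_{e,1}$ increases strictly to
$+\infty$. Pushing the points of $A\setminus Z_0$ outward along these rays
until they reach $\d A$ defines a retraction
$Z\setminus Z_0\to Z^+\setminus Z_0$. Hence the two disks are homotopic as maps
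into $(Z^+,\d Z^+)$. Since $\dim Z=\nu+m+l\geq2\nu+4$, general position makes
this homotopy an isotopy of neat embeddings. It extends to an isotopy of $Z^+$,
and then, using a collar, to an isotopy of $Z$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:hyper}}

Let $g\in\{e,f\}$, so that $|g|=1$. By \eqref{eq:near0}, a critical point of
$F_{g,\tau}$ satisfies $y=0$ and $\xi=\pm g(b)$. Since $\ip{dg,g}=0$, it also
satisfies $\tau\,dc=0$, and its critical value is $\pm1+\tau c(b)$. Thus $0$ is
a regular value of $F_{g,\tau}$ except when $\tau=1/3$. In that case the zero
level contains exactly one critical point, namely $(0,-g(0),0)$, and
$\d_\tau F_{g,\tau}>0$ there.

This point lies on the $\nu$-dimensional submanifold
$\Delta_g=\{\xi=-g(b),\ y_+=0\}$. On $\Delta_g$, the function $F_{g,\tau}$
equals $\tau c(b)-1-|y_-|^2/2$ where $\rho=1$, and it is negative elsewhere.
The Hessian at the critical point is therefore negative definite along
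$\Delta_g$, and it is positive definite in the complementary $\xi$ and $y_+$
directions. So the critical point is nondegenerate of index $\nu$. For
$\tau>1/3$, the sets
\[
\Delta_g\cap\{F_{g,\tau}\geq0\}=\Delta_g\cap\{\tau c(b)-|y_-|^2/2\geq1\}
\]
form a smooth family of neatly embedded $\nu$-disks in $\{F_{g,\tau}\geq0\}$,
which shrink to the critical point as $\tau\to1/3$. Let $D_g$ be the disk for
$\tau=1$. Letting $\tau$ decrease from $1$ to $0$ and applying the Morse lemma
at $\tau=1/3$, we conclude that
\begin{itemize}
\item[$(*)$] $\{F_{g,0}\leq0\}$ is isotopic to the union, with corners rounded,
of $\{F_{g,1}\leq0\}$ and a tubular neighborhood of $D_g$.
\end{itemize}

In the coordinates $(b,y_-)$ on $\Delta_g$, the disk $D_g$ is star-shaped and
is contained in the image of $\kappa_g$. The rest of that image lies in
$\{F_{g,1}\leq0\}$. Hence $\kappa_g$ is homotopic, as a map of pairs into
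$(Z,\{F_{g,1}\leq0\})$, to a parametrization of $D_g$.

Because $0$ is a regular value of $F_{f_s,1}$ for all $s$, there is an isotopy
$\zeta_s$ of $Z$ with $\zeta_s(\{F_{f_s,1}\leq0\})=A$. Each $\zeta_s$ sends $A'$
into $A$. Using Lemma~\ref{lem:homotopy}, we obtain homotopies of maps into
$(Z,A)$
\[
\zeta_1(D_f)\simeq\zeta_1\circ\kappa_f\simeq\kappa_f\simeq\kappa_e\simeq D_e.
\]
By Lemma~\ref{lem:position}, an isotopy preserving $A$ carries $\zeta_1(D_f)$
to $D_e$. The proposition now follows from $(*)$ and the uniqueness of tubular
neighborhoods. \qed

%*********************************************************************
\section{Invariance of the conormal bundle under the move}
\label{sec:invariance}

Proposition~\ref{prop:hyper} is the input needed for a Legendrian isotopy. To
treat the whole conormal bundle, we first extend our functions from
$\xi\in S^m$ to $\xi\in\R^{m+1}$.

\subsection{Functions without critical points}

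Choose a smooth function $r$ on $\R^{m+1}$ such that
$r(\xi)\geq\max(|\xi|,1/2)$ and $|\nabla r|\leq1$ everywhere, and
$r(\xi)=|\xi|$ for $|\xi|\geq1$. For $g\colon\R^p\to\R^{m+1}$, define a function
on $\R^p\times\R^{m+1}\times\R^q$ by
\[
G_g(b,\xi,y)=\ip{g(b),\xi}+r(\xi)Q(y).
\]

\begin{lemma}
\label{lem:cerf}
Any function without critical points which equals $G_e$ outside a compact set
can be joined to $G_e$ by a smooth path of functions without critical points,
all equal to $G_e$ outside a fixed compact set.
\end{lemma}

\begin{proof}
With a coordinate function on $\R^d$, $d\geq6$, in place of $G_e$, this is
Cerf's pseudoisotopy theorem for the disk \cite{Cer}. It therefore suffices to
find a diffeomorphism of $\R^d$ which turns $G_e$ into a coordinate function.

We have $|\d_yG_e|\geq1/2$ for $|y|\geq1$, and $|\d_\xi G_e|\geq1/2$ for
$|y|\leq1$. The vector field $\nabla G_e/|\nabla G_e|^2$ is thus bounded, and
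its flow identifies $G_e$ with the projection $G_e^{-1}(0)\times\R\to\R$. In
particular, $G_e^{-1}(0)$ is contractible. Since $G_e$ is independent of $b$,
this level set is the product of $\R^p$ with a contractible open manifold. By a
theorem of Stallings \cite{Sta}, such a product is diffeomorphic to Euclidean
space when its dimension is at least $5$.
\end{proof}

\begin{proposition}
\label{prop:functions}
There are smooth families of functions $G^s$ on
$\R^p\times\R^{m+1}\times\R^q$ and of maps $g_s\colon\R^p\to\R^{m+1}$, for
$0\leq s\leq1$, and a constant $C>1$, such that:
\begin{enumerate}
\item $g_0=e$, $g_1=f$, $G^0=G_e$, $G^1=G_f$, and $g_s(b)=e$ for $|b|\geq1$;
\item $G^s$ has no critical points;
\item $G^s$ is homogeneous of degree $1$ in $\xi$ for $|\xi|\geq C$;
\item $G^s=G_{g_s}$ wherever $|b|\geq C$ or $|y|\geq C$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $0\leq u\leq1$, set
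\[
G'_u=\ip{e,\xi}+\bigl(\rho(y)+u(1-\rho(y))\bigr)\ip{f(b)-e,\xi}+r(\xi)Q(y).
\]
Then $G'_1=G_f$, and $G'_u=G_{f_u}$ when $|b|$ or $|y|$ is large. The inequality
$|\ip{f(b)-e,\xi}|\leq2r(\xi)$ and the bound on $\rho_0'$ give
$\d_yG'_u\neq0$ for $y\neq0$, while $\d_\xi G'_u=f(b)\neq0$ for $y=0$. It
therefore remains to join $G_e$ to $G'_0$ through functions satisfying (2)--(4)
with $g_s=e$.

Identify $\{\xi\neq0\}$ with $Z\times(0,\infty)$ by means of
$z=(b,\xi/|\xi|,y)$ and $a=|\xi|$. For $a\geq1$ we have $G_e=aF_{e,0}(z)$ and
$G'_0=aF_{f,0}(z)$. By Proposition~\ref{prop:hyper},
$F_{f,0}=w\cdot(F_{e,0}\circ\psi_1)$ for a smooth positive function $w$ on $Z$
which equals $1$ outside a compact set. Consider the isotopy
\[
(z,a)\mapsto\bigl(\psi_s(z),\,w(z)^sa\bigr),
\]
and cut off its generating vector field near $a=0$. The result is an isotopy
$\Psi_s$ of $\R^p\times\R^{m+1}\times\R^q$ which is given by the displayed
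formula for large $a$, and which is the identity where $|b|$ or $|y|$ is large.

The functions $G_e\circ\Psi_s$ satisfy (2)--(4), and $G_e\circ\Psi_1=G'_0$
outside a compact set. Lemma~\ref{lem:cerf} joins $G_e$ to
$G'_0\circ\Psi_1^{-1}$. Composing that path with $\Psi_1$ joins
$G_e\circ\Psi_1$ to $G'_0$, as required.
\end{proof}

\subsection{Moving one conormal around another}

Let $(\beta,\xi,\eta)$ be the momenta dual to $(b,x,y)$. The tautological form
on $T^*\R^d$ is $\lambda=\beta\,db+\xi\,dx+\eta\,dy$, and $\omega=d\lambda$. We
have
\[
\Lag P=\{x=0,\ \beta=0,\ \eta=0\},\qquad
\Lag\Gamma=\{x=e,\ y=0,\ \beta=0\},
\]
and we use $(b,\xi,\eta)$ as coordinates on $\Lag\Gamma$. The cotangent lift of
$\sigma_g$ is
\[
\tilde\sigma_g(b,x,y;\beta,\xi,\eta)
=\bigl(b,\,x+g(b)-e,\,y;\ \beta-\d_b\ip{g(b),\xi},\,\xi,\,\eta\bigr).
\]

\begin{proposition}
\label{prop:local}
There is a conical isotopy $\Phi_s$ of $T^*\R^d$ such that $\Phi_s$ is the
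identity near $\Lag P$ for all $s$, and $\Phi_1=\tilde\sigma_f$ near
$\Lag\Gamma$.
\end{proposition}

\begin{proof}
We first construct an isotopy of $\Lag\Gamma$, then extend it, and finally
correct it on a neighborhood of $\Lag\Gamma$.

\medskip
\textbf{Tilting.} A function $G(b,\xi,y)$ determines a submanifold
\[
\Gr(G)=\{x=\d_\xi G,\ \beta=-\d_bG,\ \eta=-\d_yG\}\subset T^*\R^d,
\]
with coordinates $(b,\xi,y)$. It is Lagrangian, since
$\beta\,db-x\,d\xi+\eta\,dy$ is a primitive of $\omega$ which restricts to
$-dG$. Its intersections with $\Lag P$ are the critical points of $G$.

By parts (3) and (4) of Proposition~\ref{prop:functions}, we can choose $R>C$
such that
\begin{equation}
\label{eq:R}
|\d_yG^s|<R\,r(\xi)\qquad\text{whenever }|y|\leq C.
\end{equation}
Let $\tilde Q$ be a compactly supported function on $\R^q$ which equals $Q$ on
the ball of radius $R+1$, and set
\[
h(\xi,\eta)=-r(\xi)\,\tilde Q\bigl(\eta/r(\xi)\bigr),\qquad
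T(b,x,y;\beta,\xi,\eta)=(b,\,x+\d_\xi h,\,y+\d_\eta h;\ \beta,\xi,\eta).
\]
The map $T$ is a symplectomorphism which preserves all momenta. It fixes
$\Lag P$ pointwise, because $dh=0$ where $\eta=0$. It commutes with fiberwise
scaling where $|(\xi,\eta)|$ is large, because $h$ is homogeneous of degree $1$
there.

Write $\nabla Q(y)=Jy$, where $J$ is diagonal with entries $\pm1$. Suppose that
$|\eta|\leq R\,r(\xi)$, so that $h=-Q(\eta)/r(\xi)$. Then the image of
$(b,\xi,\eta)\in\Lag\Gamma$ under $T\circ\tilde\sigma_g$ has
\[
y=-J\eta/r(\xi),\qquad x=g(b)+Q(y)\nabla r(\xi),\qquad
\beta=-\d_b\ip{g(b),\xi},\qquad \eta=-r(\xi)Jy.
\]
In other words,
\begin{equation}
\label{eq:tilt}
T\tilde\sigma_g(b,\xi,\eta)\text{ is the point of }\Gr(G_g)
\text{ with coordinates }\bigl(b,\xi,-J\eta/r(\xi)\bigr).
\end{equation}

\medskip
\textbf{The Lagrangian isotopy.} Define $\iota_s\colon\Lag\Gamma\to T^*\R^d$ in
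two pieces. On the inner piece $|\eta|\leq R\,r(\xi)$, let
$T\iota_s(b,\xi,\eta)$ be the point of $\Gr(G^s)$ with coordinates
$(b,\xi,-J\eta/r(\xi))$. On the outer piece $|\eta|>R\,r(\xi)$, let
$\iota_s=\tilde\sigma_{g_s}$.

By \eqref{eq:tilt} and Proposition~\ref{prop:functions}(4), we in fact have
$\iota_s=\tilde\sigma_{g_s}$ whenever $|\eta|\geq C\,r(\xi)$. Hence $\iota_s$ is
a smooth family of proper Lagrangian immersions, and it is injective on each
piece. By \eqref{eq:R}, the image of the inner piece lies in
$\{|\eta|\leq R\,r(\xi)\}$, while the image of the outer piece lies in the
complement of this set. So $\iota_s$ is an embedding.

The image of the inner piece misses $\Lag P$ because $G^s$ has no critical
points, and the image of the outer piece misses $\Lag P$ because $\eta\neq0$ on
it. By \eqref{eq:tilt}, $\iota_0$ is the inclusion and $\iota_1$ is the
restriction of $\tilde\sigma_f$. Finally, $\iota_s=\iota_0$ for $|b|\geq C$, and
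$\iota_s$ commutes with fiberwise scaling where $|(\xi,\eta)|$ is large. In
particular, the moving part of the image lies over a compact subset of $\R^d$,
and its closure in the compactification is disjoint from that of $\Lag P$.

\medskip
\textbf{Extension.} The covector field $\omega(\d_s\iota_s,\cdot)$ along
$\iota_s$ pulls back to a closed $1$-form on $\Lag\Gamma\cong\R^d$. Outside a
large ball in $\Lag\Gamma$ we have $\iota_s^*\lambda=0$ for all $s$, so there
this form has the primitive $-\lambda(\d_s\iota_s)$. The complement of the ball
is connected, so this primitive extends over all of $\Lag\Gamma$. It vanishes
for large $|b|$ and is homogeneous of degree $1$ for large momenta.

Choose Hamiltonians whose values along $\iota_s$ are given by this primitive
and whose differentials along $\iota_s$ are $\omega(\d_s\iota_s,\cdot)$. Using a
partition of unity which is scale invariant near infinity, we can take them to
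be homogeneous near infinity, to vanish near $\Lag P$, and to be supported over
a compact subset of $\R^d$. They generate a conical isotopy $\Phi'_s$ which is
the identity near $\Lag P$ and satisfies $\Phi'_s\circ\iota_0=\iota_s$.

\medskip
\textbf{Correction.} The symplectomorphism
$\Theta=\tilde\sigma_f^{-1}\circ\Phi'_1$ fixes $\Lag\Gamma$ pointwise, and so it
induces the identity on the normal bundle of $\Lag\Gamma$. Let $\delta_\tau$
multiply $(x-e,y,\beta)$ by $\tau$ and fix $(b,\xi,\eta)$. Since
$\delta_\tau^*\omega=\tau\omega$, the maps
\[
\Theta_\tau=\delta_\tau^{-1}\circ\Theta\circ\delta_\tau,\qquad0<\tau\leq1,
\]
are symplectomorphisms. By Taylor's theorem they extend smoothly to $\tau=0$,
with $\Theta_0=\id$.

Each $\Theta_\tau$ fixes $\Lag\Gamma$ pointwise, is the identity for large $|b|$,
and commutes with fiberwise scaling for large $|(\xi,\eta)|$. Normalize the
Hamiltonian of this path to vanish on $\Lag\Gamma$. It then vanishes for large
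$|b|$ and is homogeneous near the boundary at infinity of $\Lag\Gamma$. Cutting
it off outside a small neighborhood of the closure of $\Lag\Gamma$, we obtain a
conical isotopy $\Theta'_s$ which is the identity near $\Lag P$ and satisfies
$\Theta'_1=\Theta$ near $\Lag\Gamma$. The isotopy
$\Phi_s=\Phi'_s\circ(\Theta'_s)^{-1}$ has the required properties.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:move}}

Let $K'$ be obtained from $K$ by an $\alpha$-move. Place the isotopy $\Phi_s$ of
Proposition~\ref{prop:local} in the chart where the move occurs, and extend it
by the identity. It is supported over some compact set
$B=\{|b|,|x|,|y|\leq C'\}$, and we may assume that $C'\geq2$.

For $\varepsilon>0$, shrink the tubes of $K$ as follows. Rescale $N_1$ by a
positive function of $(b,y)$ and $N_2$ by a positive function of $b$, where both
functions are at most $1$, equal $\varepsilon$ on a neighborhood of $B$, and
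equal $1$ for large values of their arguments. This isotopes $K$ to a
submanifold $K_\varepsilon$. If we do the same and apply $\sigma_f$ to the second
tube, we isotope $K'$ to a submanifold $K'_\varepsilon$.

Over $B$, the conormal bundles of the two tubes of $K_\varepsilon$ lie in
\[
\{|x|\leq\varepsilon,\ \beta=0,\ \eta=0\}
\qquad\text{and}\qquad
\{|(x-e,y)|\leq\varepsilon,\ \beta=0\},
\]
respectively. For small $\varepsilon$, the map $\Phi_1$ is the identity on the
first of these sets over $B$, and equals $\tilde\sigma_f$ on the second. Away
from $B$, the map $\Phi_1$ is the identity and $K_\varepsilon$ coincides with
$K'_\varepsilon$. Hence $\Phi_1(\Lag K_\varepsilon)=\Lag K'_\varepsilon$. \qed

%*********************************************************************
\section{Computations}
\label{sec:computations}

We now find knots whose complements are changed by the move. In this section
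$d=n+2\geq30$, and $\alpha$ is a generator of $\pi_9(S^3)$. We let $I$ be either
$\{1,3,9\}$, which will give the infinite family, or $\{3,9\}$, which will give
the pair with group $\Z$. Since $S^3$ is a group, its self-map of degree $j$
acts on $\pi_9(S^3)$ as multiplication by $j$, and all of its Whitehead products
vanish.

\subsection{The knots}

For $i\in I$, let $V_i\cong S^{d-1-i}\times D^i$ be a tubular neighborhood of a
round sphere inside a fixed hyperplane of $\R^d$, with the various $V_i$ in
disjoint balls. Let $V^0$ be their boundary connected sum inside the hyperplane,
formed using the outer boundary of the spherical shell $V_1$. The complement
$U^0=S^d\setminus V^0$ has the homotopy type of the suspension of the complement
of $V^0$ in the compactified hyperplane. Thus
\[
U^0\simeq\bigvee_{i\in I}S^i,
\]
where the sphere $x_i\in\pi_i(U^0)$ is a meridian of $V_i$, formed from the two
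pushoffs of a fiber $D^i$. We write $a=x_1$.

Now attach disjoint $i$-handles to $V^0$, for $i\in I$, along the boundary of one
fiber $D^i$ of each $V_i$. To specify the handles we choose their cores, together
with nonvanishing normal vector fields which extend the coorientation of $V^0$;
we then thicken each core in the remaining normal directions. By general
position, the cores can lie in any prescribed relative homotopy classes. The
vector fields exist because $\pi_{i-1}(S^{d-i-1})=0$. The result is a cooriented
hypersurface $V\subset\R^d$.

The boundary $K=\d V$ is an $n$-knot. Indeed, it is a connected sum of manifolds
obtained from $S^{d-1-i}\times S^{i-1}$ by surgery on
$\{\mathrm{pt}\}\times S^{i-1}$. Each of these is a standard sphere, because a
change of framing extends to a diffeomorphism of $S^{d-1-i}\times S^{i-1}$.

Let $s_i\subset V$ be the $i$-sphere formed by the core of the $i$-handle and the
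fiber $D^i$, and let $j_\pm\colon V\to U^0$ be the two pushoffs. Base the spheres
$s_i$ and $x_i$ by means of arcs in $\d V^0$ from a point of $\d V^0\cap K$. The
two pushoffs of such an arc are homotopic in $U^0$, by rotation around the edge
of $V^0$. With suitable orientations, the classes $w_i=j_+(s_i)\in\pi_i(U^0)$
therefore satisfy
\[
j_-(s_i)=w_i+x_i,
\]
where for $i=1$ the sum is the product in $\pi_1(U^0)=\ip{a}$. The classes $w_i$
can be prescribed arbitrarily, by the choice of cores.

\begin{definition}
Let $u=x_3\circ\alpha\in\pi_9(U^0)$, and let $\theta\in\Z[\pi_1(U^0)]$. A knot
has \textit{type $\theta$} if it is isotopic to a knot constructed as above with
\[
w_3=x_3,\qquad w_9=x_9+\theta u,\qquad\text{and, if $1\in I$,}\quad w_1=a.
\]
\end{definition}

\begin{lemma}
\label{lem:types}
A knot of type $0$ is conormally equivalent to a knot of type $\theta$, for
every $\theta$.
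\end{lemma}

\begin{proof}
It suffices to show that we can change the type by $\pm\gamma$ for any
$\gamma\in\pi_1(U^0)$. Choose an embedded arc from the central sphere $S^{d-4}$
of $V_3$ to the core of the $9$-handle, which is normal to $V$ at its ends and
otherwise disjoint from $V$. A neighborhood of this arc can be identified with
$\R^9\times\R^4\times\R^q$, $q=d-13$, in such a way that the arc is the segment
from the origin to $(0,e,0)$, the central sphere is $P$, and the core is
$\Gamma$. After an isotopy which makes $V_3$ and the $9$-handle thin, $V$ meets
this chart in
\[
(\R^9\times D^3\times\R^q)\ \cup\ \bigl(\R^9\times((e,0)+D^{d-10})\bigr),
\]
where $D^3$ and $D^{d-10}$ are small flat disks perpendicular to the arc. Thus
$K$ is in the position of Definition~\ref{def:move}, with $N_1=\d D^3$ and
$N_2=\d D^{d-10}$.

The knot obtained by an $\alpha$-move bounds the hypersurface obtained by
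applying $\sigma_f$ to the second of these two pieces of $V$. This changes only
the $9$-handle. It adds to $w_9$ the composition of $\alpha$ with the meridian
$\{0\}\times S^3\times\{0\}$ of $V_3$, based along the $9$-handle. That meridian
represents $\pm\gamma x_3$, where $\gamma$ is determined by the homotopy class of
the arc and can be chosen freely. Using $\alpha$ or $-\alpha$, we can therefore
add either of $\pm\gamma u$ to $w_9$. Since $q\geq17$, Lemma~\ref{lem:example}
and Theorem~\ref{thm:move} show that the move is a conormal equivalence.
\end{proof}

\subsection{An invariant of the complement}

For a connected space $X$, let $\Pi(X)$ be the quotient of $\pi_9(X)\otimes\F_3$
by the span of all Whitehead products $[\pi_i(X),\pi_{10-i}(X)]$ with
$2\leq i\leq8$. This is a module over $\F_3[\pi_1(X)]$, and the pair
$(\pi_1(X),\Pi(X))$ is a homotopy invariant of $X$.

\begin{proposition}
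\label{prop:module}
Let $K$ have type $\theta$. The group of $K$ is
$\pi=\ip{t,a\mid tat^{-1}=a^2}$ if $1\in I$, and $\pi=\ip{t}$ otherwise. The
$\F_3[\pi]$-module $\Pi(\R^d\setminus K)$ has the presentation
\[
\Pi_\theta=\ip{u,v\mid(t+1)u=0,\ \ (t+1)v=-\theta u}.
\]
\end{proposition}

\begin{proof}
Let $U=S^d\setminus V$. Up to homotopy, $S^d\setminus K$ is obtained from $U$ by
attaching $V\times[0,1]$ along the two pushoffs. The inclusion $U\to U^0$ is
$(d-10)$-connected, since the handles have cores of dimension at most $9$. The
inclusion $\bigvee s_i\to V$ is $(d-11)$-connected, since
$V\simeq\bigvee_i(S^i\vee S^{d-1-i})$. Hence, in computing homotopy groups and
their operations through degree $10$, we may replace $U$ by $U^0$ and $V$ by
$\bigvee s_i$. We may also ignore the difference between $\R^d$ and $S^d$.

The resulting space $Y$ is obtained from $S^1\vee U^0$ by attaching an
$(i+1)$-cell along $t\cdot j_+(s_i)-j_-(s_i)$ for each $i\in I$, where $t$ is
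the new circle. For $i=1,3,9$, these attaching maps are
\[
tat^{-1}a^{-2},\qquad(t-2)x_3,\qquad(t-2)x_9+(t-1)\theta u.
\]
This gives the group $\pi$.

Let $Y'$ be the $4$-skeleton of $Y$. The $2$-skeleton is aspherical, since it is
either a circle or a graph of circles with $\pi_1$-injective attaching maps. The
only nonzero reduced homology group of the universal cover $\tilde Y'$ is
therefore
\[
H_3(\tilde Y')=\Z[\pi]/\Z[\pi](t-2)\cong\bigoplus_{\pi/\ip{t}}\Z[\tfrac12].
\]
It follows that the classes $\gamma x_3$, with $\gamma$ running over
representatives of $\pi/\ip{t}$, define a $3$-local equivalence
$\bigvee S^3\to\tilde Y'$.

By Hilton's theorem \cite{Hil}, $\pi_9(\bigvee S^3)$ is a direct sum of one copy
of $\pi_9(S^3)$ for each sphere, copies of $\pi_9(S^5)\cong\Z/2$ and
$\pi_9(S^7)\cong\Z/2$, and copies of $\pi_9(S^9)$ generated by Whitehead
products. Every Whitehead product projects to zero in each of the summands
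$\pi_9(S^3)$. Thus the classes $\gamma u$ form a basis of $\Pi(Y')$ over $\F_3$.
Since $tu=(2x_3)\circ\alpha=2u$, we find that
$\Pi(Y')=\ip{u\mid(t-2)u=0}$.

Passing from $Y'$ to $Y$ does not change $\pi_i$ for $i\leq8$. Its effect on
$\pi_9$ is to add a free $\Z[\pi]$-summand generated by $x_9$, and to impose the
relation $(t-2)x_9+(t-1)\theta u=0$. In terms of $v=x_9+\theta u$, this relation
reads $(t-2)v=-\theta u$. Finally, $t-2=t+1$ over $\F_3$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

First take $I=\{3,9\}$. By Lemma~\ref{lem:types}, there are conormally equivalent
knots of types $0$ and $1$, and both have group $\Z$. Each generator of $\Z$ acts
as $-1$ on $\Pi_0$, while neither acts as $-1$ on
$\Pi_1\cong\F_3[t]/(t+1)^2$. So the two complements are not homotopy equivalent.

Now take $I=\{1,3,9\}$, and fix a knot of type $0$. For each odd $N\geq1$, choose
a conormally equivalent knot $K_N$ of type $\theta_N=a^N-1$. We will recover $N$
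from the homotopy type of the complement of $K_N$.

For odd $\ell$, let $\pi$ act on the set $\Z/\ell$ by $a(j)=j+1$ and $t(j)=2j$.
Let $M_\ell$ be the associated permutation module over $\F_3$, twisted by the
nontrivial character $\pi\to\{\pm1\}$. It has a basis $\delta_j$,
$j\in\Z/\ell$, with
\[
a\delta_j=\delta_{j+1},\qquad t\delta_j=-\delta_{2j}.
\]

We claim that the isomorphism class of $M_\ell$ is preserved by every
automorphism $\phi$ of $\pi$. We have $\pi=\Z[\frac12]\rtimes\ip{t}$, where
$\Z[\frac12]$ is the commutator subgroup and $a$ corresponds to $1$. The
automorphism $\phi$ acts on this subgroup as multiplication by a unit $\mu$.
Conjugation by $\phi(t)$ must again be multiplication by $2$, so $\phi(t)$ lies
in the coset of $t$. Thus $\phi(a)$ and $\phi(t)$ act on $\Z/\ell$ by
$j\mapsto j+\mu$ and $j\mapsto2j+j_0$ for some $j_0$. The bijection
$j\mapsto\mu j-j_0$ intertwines the original action with this one, and $\phi$
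preserves the character. This proves the claim. Consequently the dimension of
\[
\operatorname{Hom}_\pi(\Pi_{\theta_N},M_\ell)
=\{(u,v)\in M_\ell^2\mid(t+1)u=0,\ (t+1)v=-\theta_Nu\}
\]
depends only on the homotopy type of the complement of $K_N$.

Let $k_\ell$ be the dimension of the kernel of $t+1$ on $M_\ell$. The dimension
above is at most $2k_\ell$, with equality exactly when $\theta_N$ maps the kernel
of $t+1$ into the image of $t+1$. If $\ell$ divides $N$, then $\theta_N$ acts as
zero, and equality holds. Suppose that $\ell$ does not divide $N$. Since
$(t+1)\delta_j=\delta_j-\delta_{2j}$, the vector $\delta_0$ lies in the kernel,
and every vector in the image has $\delta_0$-coefficient zero. Hence
$\theta_N\delta_0=\delta_N-\delta_0$ is not in the image, and the inequality is
strict.

The homotopy type of the complement thus determines the set of odd divisors of
$N$, and so it determines $N$. \qed

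%*********************************************************************
\section{Linking classes detected by the conormal}
\label{sec:converse}

It remains to prove Theorem~\ref{thm:sharp}. We use Chekanov's persistence
theorem for generating functions \cite{Che} (see also \cite{EG}) in the following
form. Let $B$ and $K$ be closed manifolds, and let $\Lambda_s\subset J^1(B)$ be a
Legendrian isotopy such that $\Lambda_0$ has a generating function
$S\colon B\times K\to\R$. Then there are a nondegenerate quadratic form $Q_0$ on
some $\R^N$ and a smooth family of generating functions
$S_s\colon B\times K\times\R^N\to\R$ for $\Lambda_s$, such that $S_0=S+Q_0$ and
the functions $S_s-Q_0$ are uniformly bounded in $C^1$.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Assume (1). Then $\alpha$ is $p$-negligible, and $q\geq3p+2$. Choose a chart,
around an arc from $P$ to $K_0$, in which $P$ and $K_0$ appear as the subspaces
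$P$ and $\Gamma$ of Section~\ref{ssec:move} and the meridian of $P$ has its
standard orientation. Proposition~\ref{prop:local} gives a conical isotopy which
is the identity near $\Lag P$ and takes $\Lag K_0$ to the conormal of a sphere
representing $\alpha$. By general position, this sphere is isotopic to $K$ in
$\R^d\setminus P$. Thus (1) implies (2), and clearly (2) implies (3).

Assume (3). We identify $ST^*\R^d$ with $J^1(S^{d-1})$ by sending the unit
covector $\xi$ at the point $z$ to $(\xi,\ z-\ip{z,\xi}\xi,\ \ip{z,\xi})$. Then
$LK$ is generated by the function $\ip{\xi,z}$ on $S^{d-1}\times K$. If $S^m$
denotes the unit sphere in $P^\perp$, then $LP$ consists of the $1$-jets, at
points of $S^m$, of functions which vanish on $S^m$.

Let $S_s$ be generating functions as above for the given isotopy from $LK$ to
$LK_0$, and restrict them to $S^m\times K\times\R^N$. Because the isotopy avoids
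$LP$, zero is a regular value of each restriction. For large $C$, the pairs
\[
(X_s,X_s^-)=(\{S_s\leq0\},\{S_s\leq-C\})
\]
are therefore ambient isotopic in $S^m\times K\times\R^N$. Let a tilde denote
pullback along the path fibration of $S^m$, whose fiber is $\Omega S^m$. The
homotopy types of $X_s/X_s^-$ and $\tilde X_s/\tilde X_s^-$ are then independent
of $s$. We compute them at the two ends.

For $s=0$, let $i$ be the index of $Q_0$, and let
$D=\{\ip{\xi,z}\leq0\}\subset S^m\times K$. Retract $\R^N$ onto the negative
eigenspace of $Q_0$. In each fiber over $S^m\times K$, the pair $(X_0,X_0^-)$
becomes equivalent to $(D^i,S^{i-1})$ over $D$ and to a trivial pair elsewhere,
and a radial deformation gives
\[
X_0/X_0^-\simeq\Sigma^iD_+,\qquad
\tilde X_0/\tilde X_0^-\simeq\Sigma^i\tilde D_+.
\]
The space $D$ is a bundle of hemispheres over $K$. On the section formed by
their centers, the projection to $S^m$ is a representative of $\alpha$ followed
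by the antipodal map. Hence $D\simeq S^p$, and $\tilde D$ is equivalent to the
homotopy fiber $E_\alpha$ of $\alpha$.

For $s=1$, note that $K_0$ lies in a round ball disjoint from $P$. So there is a
small closed disk $B_0\subset S^m$ such that $\ip{\xi,z}>0$ for all $\xi\in B_0$
and $z\in K_0$. Over $B_0$, all fiberwise critical values of $S_1$ are positive,
and the fiberwise gradient flow retracts $X_1$ onto $X_1^-$. We may therefore
collapse everything over $B_0$ without changing the homotopy type of either
quotient. The path fibration is trivial over the complementary disk, and so
\[
\tilde X_1/\tilde X_1^-\simeq(X_1/X_1^-)\wedge(\Omega S^m)_+.
\]

Comparing the two ends, we see that $(E_\alpha)_+$ is stably equivalent to
$(S^p\times\Omega S^m)_+$. Now $E_\alpha$ fibers over $S^p$ with connected fiber
$\Omega S^m$. Up to homotopy, it is obtained from this fiber by attaching one
$p$-cell along $\pm\hat\alpha$, and then cells of higher dimension. Its stable
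homotopy group in degree $p-1$ is thus
\[
\pi^s_{p-1}\bigl((E_\alpha)_+\bigr)\cong
\pi^s_{p-1}\bigl((\Omega S^m)_+\bigr)/\ip{\hat\alpha}.
\]
The corresponding group for $S^p\times\Omega S^m$ is
$\pi^s_{p-1}((\Omega S^m)_+)$ itself. This is a finitely generated abelian group,
so it is not isomorphic to a proper quotient of itself. We conclude that
$\hat\alpha$ is stably trivial, which is (1).
\end{proof}

%*********************************************************************
\end{document}
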